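\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{definitionalph}[theoremalph]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\G}{G_{n,k}}
\newcommand{\tf}{\mathring\nabla^k}
\newcommand{\Lor}{L^{\frac{n}{n-k},1}(\mathbb R^n)}

\title{Sharp Sobolev inequalities for canceling operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46E35, 46E30, 52A40, 49Q22}
\keywords{Sobolev inequalities; canceling differential operators; best constants; Lorentz spaces; mean projections; optimal transport}

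\begin{document}

\begin{abstract}
Best constants and extremal functions are found for endpoint Sobolev inequalities in which the gradient is replaced with an elliptic canceling operator. For every dimension $n$ and every order $k<n$, we determine the norm of the embedding into the optimal space $L^{n/(n-k),1}$ for functions whose trace-free derivatives of order $k$ are integrable. The case $k=1$ is the isoperimetric inequality. The proof rests on a geometric theorem of independent interest: among all compact sets of given volume, convex or not, balls minimize the mean volume of the projections onto subspaces of any given dimension. A second method gives sharp $L^2$ estimates for trace-free derivatives, for the symmetric gradient of incompressible plane fields, and for cycles of any dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The Sobolev inequality for functions with integrable gradient is an exact geometric statement, namely the isoperimetric inequality. The purpose of this paper is to obtain equally exact statements for operators of arbitrary order which, in $L^1$, do not control the full gradient.

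Federer and Fleming \cite{FF} and Maz'ya \cite{Mazya} proved that
$n\omega_n^{1/n}\|u\|_{L^{n/(n-1)}}\le\|\nabla u\|_{L^1}$, where $\omega_n$ is the volume of the unit ball in $\rn$. The stronger inequality
\begin{equation}\label{alvino}
(n-1)\,\omega_n^{1/n}\,\|u\|_{L^{\frac n{n-1},1}(\rn)}\le\int_{\rn}|\nabla u|\,dx
\end{equation}
is due to Alvino \cite{Alvino}. Its constant is sharp, and its target space is optimal among rearrangement-invariant spaces.

Following the discoveries of Bourgain and Brezis \cite{BB}, Van Schaftingen \cite{VS} showed that $\nabla^k$ may be replaced, in the $L^1$ Sobolev inequality of order $k$, with any elliptic canceling operator $\mathcal A_k(D)$. This is so although $\|\mathcal A_k(D)u\|_{L^1}$ does not bound $\|\nabla^ku\|_{L^1}$, except in trivial cases \cite{Ornstein}. The Lorentz version
\begin{equation}\label{lorentz}
\|u\|_{\Lor}\le c\,\|\mathcal A_k(D)u\|_{L^1(\rn)},\qquad 1\le k<n,
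\end{equation}
was reached in special cases in \cite{SVS,HS}, and follows in general from the work of Stolyarov \cite{Sto}. Breit, Cianchi and Spector \cite{BCS} then proved that all these operators support the same Sobolev inequalities in rearrangement-invariant spaces as $\nabla^k$, with the endpoint estimate of \cite{Sto} as their key input. The theory has since been extended to anisotropic scalings \cite{Sto2} and to compact manifolds \cite{GHS}.

Thus the question of which norms can appear is settled. What the proofs of \cite{Sto,BCS} do not reveal is the isoperimetric content of \eqref{lorentz}, that is, its best constant and its extremals. They go through compactness arguments, singular integrals and interpolation, and the coarea formula behind \eqref{alvino} is not available. Optimal constants in inequalities of Bourgain--Brezis type were put forward as a problem by Brezis and Van Schaftingen \cite{BVS}. Sharp results are known for $k=n$, with target $L^\infty$ \cite{Shafrir,SS}, for weak type estimates for the Laplacian \cite{CRT}, and for certain quadratic inequalities \cite{Mazya2}. To the best of our knowledge, the best constant in \eqref{lorentz} was not known for any operator of order $k\ge2$, the full gradient $\nabla^k$ included.

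We solve this problem, for all $n$ and $k$, for the trace-free part $\tf u$ of $\nabla^ku$. This operator collects the derivatives $h(D)u$, where $h$ is a harmonic homogeneous polynomial of degree $k$. It is the gradient if $k=1$, and the trace-free Hessian if $k=2$. Put
\[
|\tf u(x)|_*=\max\big\{|h(D)u(x)|:\ h \text{ as above},\ |h|\le1\text{ on }\mathbb S^{n-1}\big\}.
\]
Theorem \ref{main} states that
\begin{equation}\label{intro-main}
(n-k)(n-k+2)\cdots(n+k-2)\;\omega_n^{k/n}\,\|u\|_{\Lor}\le\int_{\rn}|\tf u|_*\,dx,
\end{equation}
and that equality holds for $(1-|x|^2)_+^{k-1}$ and for positive superpositions of its dilates. No sign condition is imposed on $u$. The inequality \eqref{intro-main} may be regarded as an isoperimetric inequality of order $k$. It identifies the exact norm of the optimal embedding of \cite[Theorem 3.2]{BCS} for these operators and the domain space $L^1$.

The geometry behind \eqref{intro-main} concerns projections, and not perimeters. We prove in Theorem \ref{proj} that
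\begin{equation}\label{intro-proj}
\int_{\G}|\pi_{P^\perp}F|\,dP\ \ge\ \omega_{n-k}\Big(\frac{|F|}{\omega_n}\Big)^{\frac{n-k}n}
\end{equation}
for every compact set $F\subset\rn$, where the integral is the average over all $k$-dimensional subspaces $P$. Balls give equality. For convex $F$ this is a classical case of the Alexandrov--Fenchel inequalities. Milman and Yehudayoff \cite{MY} proved that, for convex bodies, the average can be replaced with the power mean of exponent $-n$, and they discuss the problem of removing convexity. For projections onto lines, convexity can be removed by the rearrangement inequality of \cite{BLL}. We are not aware of a previous proof of \eqref{intro-proj} for general compact sets in the other cases. Neither the isoperimetric inequality nor passing to the convex hull helps, since both bound the projections from above. Our argument covers every power mean of exponent at least $-n/2$.

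A second, independent method applies when the target space is $L^2$, and it works with Euclidean pointwise norms. It yields the sharp Lebesgue inequality for $\tf$ in $\R^{2k}$. It also shows that Strauss' inequality \cite{Strauss} for the symmetric gradient $\mathcal E$ holds with the isoperimetric constant,
\[
2\sqrt\pi\,\|u\|_{L^2(\R^2)}\le\int_{\R^2}|\mathcal Eu|\,dx\qquad\text{if }\operatorname{div}u=0,
\]
with equality for a rigidly rotating disk. Finally, it shows that round spheres are extremal in a Bourgain--Brezis inequality for cycles of any dimension. These results are collected in Theorem \ref{hilbert}.

Our results concern the operators and the norms just described. We do not obtain the best constant for an arbitrary elliptic canceling operator; Remark \ref{open} lists the main cases left open.

To prove \eqref{intro-main}, we restrict $u$ to affine $k$-planes. There the order of the operator equals the dimension, and $\max|u|$ obeys a sharp bound. Integration over all planes and \eqref{intro-proj} conclude the argument. The idea of deriving Lorentz estimates from projections of level sets is already used, with non-sharp constants, in \cite{SVS}. The proof of \eqref{intro-proj} uses mass transport, in the tradition of Gromov's proof of the isoperimetric inequality and of \cite{Barthe,CNV}. The new point is that the restriction of a convex potential to a plane is convex. Hence a single transport map, with a suitable heavy-tailed target, charges each plane at most once, however complicated its intersection with $F$ may be. The $L^2$ estimates come from a bounded kernel built out of reflections. This extends to general representations of $O(n)$ an idea which, for curves, goes back to Banchoff and Pohl \cite{BP} and to H\'elein \cite{Helein}.

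\section{Background}\label{back}

Throughout, $n\ge2$. We write $|F|$ for the Lebesgue measure of a subset $F$ of a Euclidean space, in the dimension of that space, and $\omega_j=\pi^{j/2}/\Gamma(1+j/2)$. The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$, and the Riesz potential $I_\alpha$ has symbol $|\xi|^{-\alpha}$.

Let $u^*$ be the decreasing rearrangement of $|u|$, and let $u^\star(x)=u^*(\omega_n|x|^n)$. For $1\le k<n$, the Lorentz norm is
\begin{align}\label{lornorm}
\|u\|_{\Lor}=\int_0^\infty s^{-\frac kn}u^*(s)\,ds
&=\frac n{n-k}\int_0^\infty|\{|u|\ge t\}|^{\frac{n-k}n}dt\\ \nonumber
&=\omega_n^{-\frac kn}\int_{\rn}\frac{u^\star(x)}{|x|^k}\,dx.
\end{align}

The Grassmannian of $k$-dimensional subspaces of $\rn$ is denoted by $\G$, its invariant probability measure by $dP$, and the orthogonal projection onto $P$ by $\pi_P$. If $S$ is a symmetric matrix, then $S_P$ stands for the map $\pi_PS:P\to P$. If $S$ is positive definite, then
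\begin{equation}\label{FT}
\int_{\G}(\det S_P)^{-\frac n2}\,dP=(\det S)^{-\frac k2}.
\end{equation}
This is the formula of Furstenberg and Tzkoni \cite{FT} for the sections of the ellipsoid $\{Sx\cdot x\le1\}$. The choice $S=I+y\otimes y$ gives
\begin{equation}\label{FT2}
\int_{\G}(1+|\pi_Py|^2)^{-\frac n2}\,dP=(1+|y|^2)^{-\frac k2}\qquad\text{for }y\in\rn.
\end{equation}
We also need two Beta integrals. The first is
\begin{equation}\label{beta}
\int_{\R^k}(1+|y|^2)^{-\frac{n+2}2}\,dy=\frac{\omega_n}{\omega_{n-k}}\qquad\text{for }1\le k\le n.
\end{equation}
The second, for $1\le k<n$ and any unit vector $\xi$, is
\begin{equation}\label{gamma}
\gamma_{n,k}:=\int_{\G}|\pi_P\xi|^k\,dP=\frac{\Gamma(k)\,\Gamma(\frac n2)}{\Gamma(\frac k2)\,\Gamma(\frac{n+k}2)}.
\end{equation}

Second derivatives of convex functions are understood in Alexandrov's sense, that is, through a second order Taylor expansion. The following theorem is due to Brenier \cite{Brenier} and McCann \cite{McCann1}, \cite[Theorem 4.4]{McCann2}.

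\begin{theoremalph}\label{brenier}
Let $f_0,f_1\ge0$ be integrable functions on $\rn$ with the same positive integral. Then there exists a convex function $\phi:\rn\to(-\infty,\infty]$ such that, at a.e.\ point $x$ of $\{f_0>0\}$, $\phi$ is finite near $x$, is twice differentiable at $x$, and
\[
f_0(x)=f_1(\nabla\phi(x))\det\nabla^2\phi(x).
\]
\end{theoremalph}

If $\psi$ is a finite convex function on an open convex set $O\subset\R^k$, and $\rho\ge0$ is a Borel function, then
\begin{equation}\label{area}
\int_O\rho(\nabla\psi)\det\nabla^2\psi\,dx\le\int_{\R^k}\rho\,dy.
\end{equation}
Indeed, $\nabla\psi$ is approximately differentiable a.e. It is injective on the set where $\nabla^2\psi$ exists and is positive definite, since $\psi$ is affine on any segment joining two points with the same gradient. So \eqref{area} follows from the area formula; see \cite[Section 5.5]{AGS}.

\subsection{Trace-free derivatives}
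Let $\mathcal H_k$ be the space of real harmonic homogeneous polynomials of degree $k$ on $\rn$. We define $\tf u(x)$ as the linear functional $h\mapsto h(D)u(x)$ on $\mathcal H_k$. It carries the same information as the trace-free part of the symmetric tensor $\nabla^ku(x)$. The symbol of $\tf$ is the evaluation functional $e_\xi\in\mathcal H_k^*$, given by $e_\xi(h)=h(\xi)$.

Two norms on $\mathcal H_k^*$ will be used. The first one, $|\cdot|_*$, is dual to the maximum norm on $\mathbb S^{n-1}$. Its unit ball is the convex hull of $\{\pm e_\xi:|\xi|=1\}$. Therefore
\begin{equation}\label{hull}
N(E)\le\Big(\max_{|\xi|=1}N(e_\xi)\Big)|E|_*\qquad\text{for every seminorm $N$ on }\mathcal H_k^*.
\end{equation}
The second one, $|\cdot|_2$, is the $O(n)$-invariant Euclidean norm, normalized so that $|e_\xi|_2=|e_\xi|_*=|\xi|^k$.

We denote by $\mathcal V_k$ the space of compactly supported functions $u\in L^1(\rn)$ such that $\tf u$ is a finite measure. Total variations of measures are written as integrals.

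Hobson's formula \cite{Hobson} says that, in any dimension,
\begin{equation}\label{hobson}
h(D)\big[f(|x|^2)\big]=2^kf^{(k)}(|x|^2)\,h(x)
\end{equation}
whenever $h$ is harmonic and homogeneous of degree $k$. Set $U(x)=(1-|x|^2)_+^{k-1}$, which is to be read as the characteristic function of the unit ball if $k=1$. By \eqref{hobson},
\begin{equation}\label{DU}
\tf U=(-1)^k\,2^{k-1}(k-1)!\;e_x\,d\sigma(x),
\end{equation}
where $\sigma$ is the surface measure on $\mathbb S^{n-1}$. In particular, $U\in\mathcal V_k$.

\section{Sharp Sobolev inequalities for elliptic canceling operators}\label{results}

We begin by recalling the class of operators introduced in \cite{VS}.

\begin{definitionalph}[{\bf Elliptic canceling operator}]
A homogeneous differential operator with constant coefficients is elliptic if its symbol $\mathcal A_k(\xi)$ is injective for every $\xi\ne0$. It is canceling if the images of the maps $\mathcal A_k(\xi)$, $\xi\ne0$, have only $0$ in common.
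\end{definitionalph}

The functionals $e_\xi$, $\xi\neq 0$, are nonzero and not all proportional. Hence $\tf$ is elliptic and canceling. If $k\ge2$, then $\nabla^ku$ is not a linear function of $\tf u$. By Ornstein's theorem \cite{Ornstein}, no bound for $\|\nabla^ku\|_{L^1}$ in terms of $\|\tf u\|_{L^1}$ holds.

For $1\le k<n$, set
\[
c_{n,k}=\prod_{j=0}^{k-1}(n-k+2j)=2^k\,\frac{\Gamma(\frac{n+k}2)}{\Gamma(\frac{n-k}2)}.
\]

\begin{theorem}[{\bf Sharp Sobolev inequality of order $k$}]\label{main}
Let $1\le k<n$. Then
\begin{equation}\label{maineq}
c_{n,k}\,\omega_n^{k/n}\,\|u\|_{\Lor}\le\int_{\rn}|\tf u|_*
\end{equation}
for every $u\in\mathcal V_k$. Equality holds whenever
\begin{equation}\label{extremals}
u(x)=\pm\int_0^\infty U\Big(\frac{x-x_0}R\Big)\,d\lambda(R)
\end{equation}
for some $x_0\in\rn$ and some finite nonnegative measure $\lambda$ with compact support in $(0,\infty)$.
\end{theorem}

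The function \eqref{extremals} is smooth if $\lambda$ has a smooth density. The constant is thus attained in $C^\infty_c(\rn)$.

\begin{example}
Let $k=2$, and let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\nabla^2u$. The maximum norm on $\mathcal H_2$ is the operator norm on trace-free symmetric matrices. By duality, \eqref{maineq} reads
\[
n(n-2)\,\omega_n^{2/n}\,\|u\|_{L^{\frac n{n-2},1}(\rn)}\le\int_{\rn}\min_{t\in\R}\sum_{i=1}^n|\lambda_i-t|\,dx.
\]
For $n=3$, the integrand on the right is $\lambda_3-\lambda_1$.
\end{example}

The Hardy--Littlewood inequality and \eqref{lornorm} turn Theorem \ref{main} into the next statement.

\begin{corollary}[{\bf Sharp Hardy inequality}]
Let $1\le k<n$. Then
\[
c_{n,k}\int_{\rn}\frac{|u(x)|}{|x|^k}\,dx\le\int_{\rn}|\tf u|_*
\]
for every $u\in\mathcal V_k$, with equality for the functions \eqref{extremals} with $x_0=0$.
\end{corollary}

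Theorem \ref{main} is a consequence of a stronger inequality, whose right-hand side involves the derivatives along each subspace separately. Given $P\in\G$ and a unit vector $\theta\in P$, let $Z_{P,\theta}$ be the zonal harmonic of degree $k$ on $P$ with pole $\theta$. We normalize it by $Z_{P,\theta}(\theta)=1$, and extend it to $\rn$ by composition with $\pi_P$. Then $Z_{P,\theta}\in\mathcal H_k$, and
\begin{equation}\label{zonal}
\max_\theta|Z_{P,\theta}(\xi)|=|\pi_P\xi|^k\qquad\text{for }\xi\in\rn,
\end{equation}
since a zonal harmonic attains its maximum modulus on the sphere at its pole \cite[Chapter IV]{SW}. Define
\[
W_P(u)=\int_{\rn}\max_\theta|Z_{P,\theta}(D)u|\,dx.
\]

\begin{theorem}[{\bf Directional form}]\label{directional}
Let $1\le k<n$, and let $u\in C^\infty_c(\rn)$ be nonzero. Then
\begin{equation}\label{direq}
\gamma_{n,k}\,c_{n,k}\,\omega_n^{k/n}\|u\|_{\Lor}\le\Big(\int_{\G}W_P(u)^{-\frac n2}\,dP\Big)^{-\frac2n}\le\gamma_{n,k}\int_{\rn}|\tf u|_*\,dx.
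\end{equation}
\end{theorem}

We turn to $L^2$ estimates. In the next theorem, $\mathcal Eu=\frac12(\nabla u+\nabla u^T)$, and matrices and $d$-vectors carry their Euclidean norms. A $d$-cycle is a compactly supported finite measure $F$, with values in the space $\Lambda_d$ of $d$-vectors of $\rn$, such that $\sum_i\partial_i(\iota_iF)=0$. Here $\iota_i$ is the contraction with the $i$-th basis vector. The $1$-cycles are the divergence-free vector measures with compact support.

\begin{theorem}[{\bf Sharp inequalities with target $L^2$}]\label{hilbert}
\noindent{\rm (i)} Let $k\ge1$ and $n=2k$. For every $u\in\mathcal V_k$,
\begin{equation}\label{h1}
\|u\|_{L^2(\R^{2k})}^2\le\frac{(2k-2)!}{(4\pi)^k\,(3k-2)!}\Big(\int_{\R^{2k}}|\tf u|_2\Big)^2.
\end{equation}
Equality holds for $u=U$.

\noindent{\rm (ii)} Let $u\in L^1(\R^2,\R^2)$ have compact support. If $\operatorname{div}u=0$ and $\mathcal Eu$ is a finite measure, then
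\begin{equation}\label{h2}
\|u\|_{L^2(\R^2)}^2\le\frac1{4\pi}\Big(\int_{\R^2}|\mathcal Eu|\Big)^2.
\end{equation}
Equality holds for $u(x)=(-x_2,x_1)\chi_{\{|x|<1\}}$.

\noindent{\rm (iii)} Let $1\le d\le n-1$. For every $d$-cycle $F$ in $\rn$,
\begin{equation}\label{h3}
\|I_{n/2}F\|_{L^2(\rn)}^2\le\frac{n\,\omega_n}{2d\,(2\pi)^n}\Big(\int_{\rn}|F|\Big)^2.
\end{equation}
Equality holds for oriented round spheres of dimension $d$.
\end{theorem}

\begin{example}
If $n=4$, then $|\mathring\nabla^2u|_2^2=\frac43|\nabla^2u-\frac14\Delta u\,I|^2$, and \eqref{h1} becomes
\[
12\pi\,\|u\|_{L^2(\R^4)}\le\int_{\R^4}\big|\nabla^2u-\tfrac14\Delta u\,I\big|\,dx.
\]
\end{example}

\begin{remark}
By duality, \eqref{h3} with $d=1$ bounds the circulation of a field $\varphi$ along a closed curve by the length of the curve times $\|\varphi\|_{\dot H^{n/2}}$, and circles are optimal. This is the Hilbertian counterpart of the problem studied in \cite{BVS}. We do not claim this particular case as new: it is close to the inequality of \cite{BP}, and explicit constants for it appear in \cite{Mazya2}.
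\end{remark}

\begin{remark}\label{open}
We do not know whether \eqref{maineq} remains true with $|\cdot|_*$ replaced by the smaller norm $|\cdot|_2$. Nor do we know the best constant for the target $L^{n/(n-k)}$ when $k\ge2$ and $n\ne2k$, or the best constant for $\mathcal E$ outside the case treated in Theorem \ref{hilbert}(ii). We do not claim that the extremals exhibited above are the only ones.
\end{remark}

\section{An isoperimetric inequality for projections}\label{S:proj}

This section contains the geometric core of the paper.

\begin{theorem}[{\bf Projections of compact sets}]\label{proj}
Let $1\le k<n$, and let $F\subset\rn$ be compact. Then
\begin{equation}\label{projeq}
\int_{\G}|\pi_{P^\perp}F|\,g(P)\,dP\ge\omega_{n-k}\Big(\frac{|F|}{\omega_n}\Big)^{\frac{n-k}n}\Big(\int_{\G}g^{\frac n{n+2}}\,dP\Big)^{\frac{n+2}n}
\end{equation}
for every bounded Borel function $g\ge0$ on $\G$. In particular, \eqref{intro-proj} holds. More generally, if $|F|>0$, then
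\begin{equation}\label{projmean}
\Big(\int_{\G}|\pi_{P^\perp}F|^{-\frac n2}\,dP\Big)^{-\frac2n}\ge\omega_{n-k}\Big(\frac{|F|}{\omega_n}\Big)^{\frac{n-k}n}.
\end{equation}
Equality holds in \eqref{intro-proj} and \eqref{projmean} if $F$ is a ball.
\end{theorem}

\begin{proof}
The function $P\mapsto|\pi_{P^\perp}F|$ is upper semicontinuous, and hence Borel. Set $m=\int_{\G}g^{n/(n+2)}dP$. We may assume that $m>0$ and $|F|>0$. For $y\in\rn$, define
\[
\rho(y)=(1+|y|^2)^{-\frac{n+2}2},\qquad
H(y)=\int_{\G}\big(g(P)\,\rho(\pi_Py)\big)^{\frac n{n+2}}\,dP.
\]
The target density of our transport will be $H^{(n+2)/k}$. We denote its integral over $\rn$ by $J$.

\smallskip\noindent\emph{Step 1: the mass of the target.} Since $g$ is bounded, \eqref{FT2} shows that $H^{(n+2)/k}$ is at most a multiple of $\rho$. Hence $J<\infty$. We claim that
\begin{equation}\label{J}
J\ge\omega_n\,m^{\frac{n+2}k}.
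\end{equation}
Let $w(y)=(1+|y|^2)^{-(n+2-k)/2}$. The integral
$\int_{\rn}(1+|\pi_Py|^2)^{-n/2}w(y)\,dy$
does not depend on $P$, because $w$ is radial. It therefore equals its average over $\G$. By \eqref{FT2} and \eqref{beta}, this average is $\int_{\rn}\rho\,dy=\omega_n$. Fubini's theorem and H\"older's inequality now give
\[
m\,\omega_n=\int_{\rn}Hw\,dy\le J^{\frac k{n+2}}\Big(\int_{\rn}\rho\,dy\Big)^{\frac{n+2-k}{n+2}}=J^{\frac k{n+2}}\,\omega_n^{1-\frac k{n+2}},
\]
which is \eqref{J}.

\smallskip\noindent\emph{Step 2: each plane is charged at most once.} Apply Theorem \ref{brenier} with $f_0=\frac J{|F|}\chi_F$ and $f_1=H^{(n+2)/k}$. We obtain a convex function $\phi$ and a Borel set $F_0\subset F$, of full measure in $F$, with the following properties. The set $F_0$ lies in the interior $O$ of $\{\phi<\infty\}$, the function $\phi$ is twice differentiable at each point of $F_0$, and
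\begin{equation}\label{MA}
H(\nabla\phi(x))^{\frac{n+2}k}\det\nabla^2\phi(x)=\frac J{|F|}\qquad\text{for }x\in F_0.
\end{equation}
In particular, $\nabla^2\phi$ is positive definite on $F_0$.

Fix $P\in\G$ and $z\in P^\perp$. The restriction of $\phi$ to $O\cap(z+P)$ is convex. At each point of $F_0\cap(z+P)$ it is twice differentiable, with gradient $\pi_P\nabla\phi$ and Hessian $(\nabla^2\phi)_P$. Owing to \eqref{area} and \eqref{beta},
\[
\int_{F_0\cap(z+P)}\rho(\pi_P\nabla\phi)\det(\nabla^2\phi)_P\,d\mathcal L^k\le\int_P\rho\,d\mathcal L^k=\frac{\omega_n}{\omega_{n-k}}.
\]
The left-hand side vanishes unless $z\in\pi_{P^\perp}F$. We integrate in $z$, multiply by $g(P)$, and integrate in $P$. The result is
\begin{equation}\label{upper}
\int_{F_0}\int_{\G}g(P)\,\rho(\pi_P\nabla\phi)\det(\nabla^2\phi)_P\,dP\,dx\le\frac{\omega_n}{\omega_{n-k}}\int_{\G}|\pi_{P^\perp}F|\,g(P)\,dP.
\end{equation}

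\smallskip\noindent\emph{Step 3: a pointwise lower bound.} Let $y\in\rn$, and let $S$ be positive definite. H\"older's inequality, with exponents $\frac{n+2}n$ and $\frac{n+2}2$, yields
\[
H(y)\le\Big(\int_{\G}g(P)\,\rho(\pi_Py)\det S_P\,dP\Big)^{\frac n{n+2}}\Big(\int_{\G}(\det S_P)^{-\frac n2}\,dP\Big)^{\frac2{n+2}}.
\]
By \eqref{FT}, the last factor equals $(\det S)^{-k/(n+2)}$. Consequently,
\[
\int_{\G}g(P)\,\rho(\pi_Py)\det S_P\,dP\ge\Big(H(y)^{\frac{n+2}k}\det S\Big)^{\frac kn}.
\]
Choose $y=\nabla\phi(x)$ and $S=\nabla^2\phi(x)$. By \eqref{MA}, the inner integral in \eqref{upper} is at least $(J/|F|)^{k/n}$ at every $x\in F_0$. Thanks to \eqref{J}, the left-hand side of \eqref{upper} is then at least
\[
|F|^{\frac{n-k}n}J^{\frac kn}\ge|F|^{\frac{n-k}n}\,\omega_n^{\frac kn}\,m^{\frac{n+2}n}.
\]
This proves \eqref{projeq}.

The choice $g=1$ gives \eqref{intro-proj}. If $|F|>0$, then $|\pi_{P^\perp}F|\ge|F|/(\omega_k(\operatorname{diam}F)^k)$. So $g(P)=|\pi_{P^\perp}F|^{-(n+2)/2}$ is bounded, and this choice gives \eqref{projmean}. The assertion about balls is immediate.
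\end{proof}

\section{A reflection inequality}\label{S:refl}

For $z\in\rn\setminus\{0\}$, let $R_z\in O(n)$ be the reflection in the hyperplane $z^\perp$. We shall use that
\begin{equation}\label{swap}
R_{x-y}\,x=y\qquad\text{if }|x|=|y|\text{ and }x\ne y.
\end{equation}

Let $\varrho$ be a continuous orthogonal representation of $O(n)$ on a finite-dimensional Euclidean space $V$. Assume that nonzero subspaces $V_\xi\subset V$, $\xi\ne0$, are given, subject to two conditions:
\begin{itemize}
\item $V_{t\xi}=V_\xi$ for $t\neq0$, and $\varrho(Q)V_\xi=V_{Q\xi}$ for $Q\in O(n)$;
\item the stabilizer of $\xi$ in $O(n)$ acts irreducibly on $V_\xi$.
\end{itemize}
A compactly supported finite $V$-valued measure $F$ is called admissible if $F(\rn)=0$ and $\widehat F(\xi)\in V_\xi+iV_\xi$ for every $\xi\ne0$.

\begin{theorem}[{\bf Reflection inequality}]\label{refl}
Suppose that there exist a sign $\varepsilon\in\{-1,1\}$ and a nonzero admissible measure $F_0=\tau\,|F_0|$, without atoms, such that
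\begin{equation}\label{cov}
\varrho(R_{x-y})\,\tau(x)=\varepsilon\,\tau(y)\qquad\text{for $|F_0|\otimes|F_0|$-a.e.\ }(x,y).
\end{equation}
Then $\|I_{n/2}F_0\|_{L^2}<\infty$, and every admissible $F$ satisfies
\begin{equation}\label{refleq}
\|I_{n/2}F\|_{L^2(\rn)}\le\frac{\|I_{n/2}F_0\|_{L^2(\rn)}}{\int_{\rn}|F_0|}\int_{\rn}|F|.
\end{equation}
\end{theorem}

\begin{proof}
The kernel $K(z)=\varrho(R_z)$ is even, smooth away from $0$, and homogeneous of degree $0$. Its values are symmetric orthogonal maps. For a finite measure $F$ without atoms, set
\[
\mathcal Q(F)=\iint\langle K(x-y)\,dF(x),dF(y)\rangle.
\]
Then
\begin{equation}\label{Qbound}
|\mathcal Q(F)|\le\Big(\int_{\rn}|F|\Big)^2,\qquad\mathcal Q(F_0)=\varepsilon\Big(\int_{\rn}|F_0|\Big)^2,
\end{equation}
the second relation being a consequence of \eqref{cov}.

The Fourier transform of $K$ is the sum of a constant matrix times the Dirac mass at $0$ and of a principal value distribution \cite[Chapter IV, Section 4]{SW}. The latter is given by a function $M$ that is smooth away from $0$ and homogeneous of degree $-n$. The matrices $M(\xi)$ are real and symmetric, and $M(Q\xi)=\varrho(Q)M(\xi)\varrho(Q)^{-1}$ for $Q\in O(n)$. The quadratic form of $M(\xi)$ on $V_\xi$ is thus invariant under an irreducible action, and so it is a multiple of $|v|^2$. By equivariance and homogeneity, there exists $c\in\R$ such that
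\[
\langle M(\xi)v,v\rangle=c\,|\xi|^{-n}|v|^2\qquad\text{for }\xi\ne0,\ v\in V_\xi.
\]
If $F$ is smooth and admissible, then $\widehat F$ is a Schwartz function vanishing at $0$. Hence the Dirac mass gives no contribution, the principal value converges absolutely, and
\begin{equation}\label{Qid}
\mathcal Q(F)=\frac c{(2\pi)^n}\int_{\rn}\frac{|\widehat F(\xi)|^2}{|\xi|^n}\,d\xi=c\,\|I_{n/2}F\|_{L^2}^2.
\end{equation}

Let $\eta_\delta$ be standard mollifiers, and let $F$ be any admissible measure. The functions $F*\eta_\delta$ are admissible, and their $L^1$ norms do not exceed $\int|F|$. Since $|\widehat\eta_\delta|\le1$ and $\widehat\eta_\delta\to1$ pointwise, $\|I_{n/2}(F*\eta_\delta)\|_{L^2}$ tends to $\|I_{n/2}F\|_{L^2}$, whether the latter is finite or not. From \eqref{Qbound} and \eqref{Qid} we infer that
\begin{equation}\label{cbound}
|c|\,\|I_{n/2}F\|_{L^2}^2\le\Big(\int_{\rn}|F|\Big)^2,
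\end{equation}
provided that $c\ne0$.

The kernel $K$ is bounded and continuous away from $0$, and the diagonal is negligible for $|F_0|\otimes|F_0|$. By dominated convergence, $\mathcal Q(F_0*\eta_\delta)\to\mathcal Q(F_0)\ne0$. Hence $c\ne0$, and \eqref{Qid} extends to $F_0$. By \eqref{Qbound}, equality holds in \eqref{cbound} for $F_0$. The inequality \eqref{refleq} follows.
\end{proof}

\section{Proofs of the main results}\label{proofs}

The next lemma is the sharp embedding into $L^\infty$ in the case where the order equals the dimension. Representation formulas with bounded kernels are the standard tool for such embeddings; compare \cite{Shafrir,SS}. We write $Z_\theta$ for the zonal harmonic of degree $k$ on $\R^k$ with pole $\theta$, normalized by $Z_\theta(\theta)=1$, and we set
\[
\beta_k=2^{k-1}(k-1)!\,k\,\omega_k=\frac{2^k\pi^{k/2}\,\Gamma(k)}{\Gamma(\frac k2)}.
\]

\begin{lemma}\label{planar}
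Let $k\ge1$ and $v\in C^\infty_c(\R^k)$. Then
\[
\beta_k\max_{\R^k}|v|\le\int_{\R^k}\max_\theta|Z_\theta(D)v|\,dx.
\]
\end{lemma}

\begin{proof}
By translation, it suffices to prove that
\begin{equation}\label{rep}
\int_{\R^k}\big(Z_{x/|x|}(D)v\big)(x)\,dx=(-1)^k\beta_k\,v(0).
\end{equation}
Both sides are unchanged if $v$ is composed with an element of $O(k)$. After averaging over this group, we may assume that $v$ is radial. Then $v(x)=f(|x|^2)$ for a smooth compactly supported function $f$. By \eqref{hobson}, the integrand in \eqref{rep} equals $2^k|x|^kf^{(k)}(|x|^2)$. Its integral is
\[
k\,\omega_k\,2^{k-1}\int_0^\infty s^{k-1}f^{(k)}(s)\,ds=(-1)^k\,k\,\omega_k\,2^{k-1}(k-1)!\,f(0),
\]
as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{directional}]
Let $F_t=\{|u|\ge t\}$, which is a compact set for $t>0$. Fix $P\in\G$. Apply Lemma \ref{planar} to the restriction of $u$ to each plane $z+P$, and integrate over $z\in P^\perp$. The maximum of $|u|$ on $z+P$ is at least $t$ if and only if $z\in\pi_{P^\perp}F_t$. Hence
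\begin{equation}\label{slice}
W_P(u)\ge\beta_k\int_{P^\perp}\max_{z+P}|u|\,dz=\beta_k\int_0^\infty|\pi_{P^\perp}F_t|\,dt.
\end{equation}
Since $u\ne0$, some $F_t$ contains a ball. So $W_P(u)$ is bounded below by a positive constant, and $g(P)=W_P(u)^{-(n+2)/2}$ is bounded. Set
\[
m=\int_{\G}W_P(u)^{-\frac n2}\,dP=\int_{\G}g^{\frac n{n+2}}\,dP.
\]
Multiply \eqref{slice} by $g(P)$ and integrate over $\G$. Theorem \ref{proj} and \eqref{lornorm} give
\begin{align*}
m&\ge\beta_k\,\omega_{n-k}\,\omega_n^{\frac kn-1}\,m^{\frac{n+2}n}\int_0^\infty|F_t|^{\frac{n-k}n}\,dt\\
&=\beta_k\,\frac{(n-k)\,\omega_{n-k}}{n\,\omega_n}\;\omega_n^{\frac kn}\,m^{\frac{n+2}n}\,\|u\|_{\Lor}.
\end{align*}
By \eqref{gamma},
\[
\beta_k\,\frac{(n-k)\,\omega_{n-k}}{n\,\omega_n}=\frac{2^k\,\Gamma(k)\,\Gamma(\frac n2)}{\Gamma(\frac k2)\,\Gamma(\frac{n-k}2)}=\gamma_{n,k}\,c_{n,k}.
\]
The first inequality in \eqref{direq} is thus established.

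For the second one, Jensen's inequality gives
\[
m^{-\frac2n}\le\int_{\G}W_P(u)\,dP=\int_{\rn}N(\tf u)\,dx,
\]
where $N(E)=\int_{\G}\max_\theta|E(Z_{P,\theta})|\,dP$. This is a seminorm on $\mathcal H_k^*$. By \eqref{zonal} and \eqref{gamma}, we have $N(e_\xi)=\gamma_{n,k}$ for every unit vector $\xi$. Hence $N\le\gamma_{n,k}|\cdot|_*$, by \eqref{hull}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For smooth $u$, the inequality \eqref{maineq} is contained in Theorem \ref{directional}. Given $u\in\mathcal V_k$, apply it to $u*\eta_\delta$. Mollification does not increase the right-hand side. Along a subsequence, $u*\eta_\delta\to u$ a.e., and the Lorentz norm has the Fatou property. Thus \eqref{maineq} holds for $u$.

Next, by \eqref{lornorm} and \eqref{DU},
\begin{align*}
c_{n,k}\,\omega_n^{k/n}\|U\|_{\Lor}&=c_{n,k}\int_{\rn}\frac{U(x)}{|x|^k}\,dx
=c_{n,k}\,\frac{n\omega_n}2\,\frac{\Gamma(\frac{n-k}2)\,\Gamma(k)}{\Gamma(\frac{n+k}2)}\\
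&=2^{k-1}(k-1)!\,n\,\omega_n=\int_{\rn}|\tf U|_*.
\end{align*}
By scaling, equality holds in \eqref{maineq} for each of the functions $U_R=U(\cdot/R)$. Now let $u=\int U_R\,d\lambda(R)$. Then $u=u^\star$ a.e., and therefore
\[
\int_{\rn}|\tf u|_*\le\int_0^\infty\!\!\int_{\rn}|\tf U_R|_*\,d\lambda(R)=c_{n,k}\int_{\rn}\frac{u(x)}{|x|^k}\,dx=c_{n,k}\,\omega_n^{k/n}\|u\|_{\Lor}.
\]
So equality holds for $u$, and hence for all the functions \eqref{extremals}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}]
Each part is an application of Theorem \ref{refl}. In parts (i) and (ii) the spaces $V_\xi$ are lines, so that irreducibility is automatic.

\smallskip\noindent\emph{Part (i).} Take $V=(\mathcal H_k^*,|\cdot|_2)$, with the action $\varrho(Q)e_\xi=e_{Q\xi}$, and $V_\xi=\R e_\xi$. If $u\in\mathcal V_k$, then the Fourier transform of $\tf u$ is $i^k\widehat u(\xi)e_\xi$. Hence $\tf u$ is admissible. Since $n=2k$, we have $\|I_{n/2}\tf u\|_{L^2}=\|u\|_{L^2}$. By \eqref{DU} and \eqref{swap}, the measure $F_0=\tf U$ satisfies \eqref{cov} with $\varepsilon=1$. It remains to compute the constant. Since $n\omega_n=2\pi^k/(k-1)!$,
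\[
\|U\|_{L^2}^2=\frac{n\omega_n}2\,\frac{(k-1)!\,(2k-2)!}{(3k-2)!}=\frac{\pi^k(2k-2)!}{(3k-2)!},\qquad\int_{\rn}|\tf U|_2=(2\pi)^k.
\]
These values give \eqref{h1}.

\smallskip\noindent\emph{Part (ii).} Let $V$ be the space of trace-free symmetric $2\times2$ matrices, on which $O(2)$ acts by conjugation. Write $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $\xi^\perp=(-\xi_2,\xi_1)$, and take $V_\xi=\R\,\xi\odot\xi^\perp$. If $\operatorname{div}u=0$, then $\widehat u(\xi)$ is a complex multiple of $\xi^\perp$. Hence $\mathcal Eu$ is admissible, and $\|I_1\mathcal Eu\|_{L^2}=\|u\|_{L^2}/\sqrt2$.

The field $u_0=x^\perp\chi_{\{|x|<1\}}$ is divergence free, and $\mathcal Eu_0=-x\odot x^\perp\,d\sigma$. For distinct $x,y\in\mathbb S^1$, the reflection $R_{x-y}$ maps $x$ to $y$ and $x^\perp$ to $-y^\perp$. Thus \eqref{cov} holds with $\varepsilon=-1$. Finally, $\|u_0\|_{L^2}^2=\pi/2$ and $\int|\mathcal Eu_0|=\sqrt2\,\pi$, whence \eqref{h2} follows.

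\smallskip\noindent\emph{Part (iii).} Take $V=\Lambda_d$ with the natural action, and let $V_\xi$ consist of the $d$-vectors of the hyperplane orthogonal to $\xi$. The orthogonal group of this hyperplane acts irreducibly on $V_\xi$. If $F$ is a $d$-cycle, then the contraction of $\widehat F(\xi)$ with $\xi$ vanishes, that is, $\widehat F(\xi)\in V_\xi+iV_\xi$. Letting $\xi\to0$ along all directions shows that $\widehat F(0)=0$. So $F$ is admissible.

Let $F_0$ be the oriented unit sphere of $\R^{d+1}\subset\rn$. Its orientation $\tau(x)$ is the contraction with $x$ of the unit $(d+1)$-vector of $\R^{d+1}$. For distinct $x,y$ on this sphere, $R_{x-y}$ reverses that $(d+1)$-vector and maps $x$ to $y$. Hence \eqref{cov} holds with $\varepsilon=-1$, and $F_0$ is extremal. The same is true of its images under rigid motions and dilations.

By the proof of Theorem \ref{refl}, the best constant in \eqref{h3} is $1/|c|$, with $c$ as in \eqref{Qid}. To find $c$, note that
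\[
\langle K(z)a,b\rangle=\langle a,b\rangle-2\sum_{i,j}\frac{z_iz_j}{|z|^2}\langle\iota_ia,\iota_jb\rangle,\qquad\sum_i\langle\iota_ia,\iota_ib\rangle=d\,\langle a,b\rangle
\]
for $a,b\in\Lambda_d$, and that
\[
2\,\frac{z_iz_j}{|z|^2}=\partial_i\partial_j\big(|z|^2\log|z|\big)-\delta_{ij}\big(2\log|z|+1\big).
\]
Let $F$ be a smooth $d$-cycle. The term with second derivatives does not contribute to $\mathcal Q(F)$, as an integration by parts shows. The constant terms do not contribute either, since $\int F=0$. Away from the origin, the Fourier transform of $\log|z|$ is $-\frac{(2\pi)^n}{n\omega_n}|\xi|^{-n}$. Therefore
\[
\mathcal Q(F)=2d\iint\log|x-y|\,\langle F(x),F(y)\rangle\,dx\,dy=-\frac{2d\,(2\pi)^n}{n\,\omega_n}\,\|I_{n/2}F\|_{L^2}^2.
\]
This determines $c$, and \eqref{h3} follows.
\end{proof}

\end{document}
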